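\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllry}[thrm]{Corollary}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bj}{\mathbf{j}}
\begin{document}
\title{Large gaps between primes in almost all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that almost every block of $K$ consecutive gaps between primes up to $X$ contains a gap of size $\gg(\log X)(\log\log K)$, uniformly for large $K\le X$, and that for long blocks the bound rises to the size of the largest known gaps. In particular, gaps exceeding any fixed multiple of Rankin's bound occur in almost every block of $\exp((\log X)^{o(1)})$ consecutive primes.
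\end{abstract}
\maketitle

\section{Introduction}
Write $d_n=p_{n+1}-p_n$ and $G(X)=\max_{p_n\le X}d_n$, let $\log_j$ be the $j$-th iterate of the logarithm, and put
\[
R_0(X)=\frac{(\log X)(\log_2X)(\log_4X)}{(\log_3X)^2},\qquad R(X)=R_0(X)\log_2X.
\]
Building on work of Westzynthius and Erd\H os, Rankin \cite{Rankin} proved that $G(X)\gg R_0(X)$. Maynard \cite{MaynardLarge} and, independently, Ford, Green, Konyagin and Tao \cite{FGKT} showed that $d_n/R_0(p_n)$ is unbounded, and the five authors together \cite{FGKMT} gained a factor $\log_3X$. After a further advance by the tilted sieve of GPT-5.6 Sol (see \cite{Freiberg}), the best known bound is $G(X)\gg R(X)$, due to OpenAI \cite{OAIlong}.

These results say little about where, or how often, large gaps occur. Carried out inside an interval of length $Y$ near $X$, the constructions produce $O(R(Y))$ consecutive composite numbers. This is less than the average gap once $\log Y<(\log X)/(\log_2X)^2$. At the opposite extreme, OpenAI \cite{OAIdensity} proved that for each \emph{fixed} $\lambda$ a positive proportion of gaps exceed $\lambda\log p_n$. Here we show that large gaps occur close to almost every prime, by an estimate which covers the whole range between these two results.

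\begin{thrm}\label{thrm:Main}
There is an absolute constant $c>0$ with the following property. Let $X$ be large, let $3\le K\le X$ be an integer, and put
\[
v=16+\frac{\log_2X}{\log\bigl((\log X)(\log_2X)/\log K\bigr)}.
\]
Then all but $O(\pi(X)\exp(-(\log K)^c))$ primes $p_n\le X$ satisfy
\begin{equation}\label{eq:Main}
\max_{0\le i<K}d_{n+i}\ge c\,(\log X)(\log_2K)\,\frac{v\log_2v}{\log v}.
\end{equation}
If $\epsilon>0$ and $\log K\le(\log X)^{1/10}$, the same holds with \eqref{eq:Main} replaced by
\begin{equation}\label{eq:Explicit}
\max_{0\le i<K}d_{n+i}\ge\Bigl(\frac14-\epsilon\Bigr)(\log X)(\log_2K),
\end{equation}
the constants in the bound for the exceptional set now depending on $\epsilon$.
\end{thrm}

For any fixed $t>0$, we can take $\log_2K\sim5tR_0(X)/\log X$ in \eqref{eq:Explicit}. Thus the gaps of size $tR_0(X)$, which exist by \cite[Theorem 1]{MaynardLarge}, appear in almost every block of $\exp((\log X)^{o(1)})$ consecutive primes. We also obtain lower bounds for the number of large gaps.

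\begin{crllry}\label{crllry:Count}
Fix $0<\epsilon\le1$ and $C>0$, and let $X$ be sufficiently large.
\begin{enumerate}
\item Uniformly for $\lambda_0(\epsilon)\le\lambda\le(\log_2X)/50$ we have
\[\#\{p_n\le X:d_n\ge\lambda\log X\}\ge\pi(X)\exp\bigl(-e^{(4+\epsilon)\lambda}\bigr).\]
\item At least $X\exp(-(\log X)/(\log_2X)^{C})$ primes $p_n\le X$ satisfy $d_n\gg_CR(X)$.
\end{enumerate}
\end{crllry}

Part (1) is an explicit and uniform version of the theorem of \cite{OAIdensity}, and part (2) contains the theorem of \cite{OAIlong}. We use neither theorem in the proof, but our sieve weight is modelled on that of \cite{OAIlong}, as presented in \cite[\S3]{Radomskii}. Section \ref{sec:Idea} describes what is borrowed and what is changed.

\begin{rmk}
Theorem \ref{thrm:Main} does not increase the order of the known lower bound for $G(X)$ itself. It also falls short of the Poisson model (compare \cite{Gallagher}), which predicts $\log K$ in place of $\frac14\log_2K$ in \eqref{eq:Explicit}.
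\end{rmk}

\section{The Erd\H os-Rankin construction}
We put $x=\log X$ and fix $0<\epsilon\le1/100$ and $0<\eta\le1/10$. Implied constants may depend on $\epsilon$ and $\eta$, and $X$ is large in terms of them. Let
\[
P_w=\prod_{p\le w}p,\qquad V_w=\prod_{p\le w}\Bigl(1-\frac1p\Bigr),\qquad S(n;H,w)=\#\{1\le s\le H:(n+s,P_w)=1\}.
\]
We use two standard sieve estimates (see \cite[Chapter 6]{FI}), both uniform in $n$. The first is $S(n;H,w)\ll HV_w$ for $2\le w\le H$. The second is the fundamental lemma
\begin{equation}\label{eq:FL}
S(n;H,w)=(1+o(1))HV_w\qquad\text{as }(\log H)/(\log w)\to\infty.
\end{equation}
When $w$ is close to $H$, the classical construction gives a residue class with far fewer survivors than this.

\begin{lmm}\label{lmm:ER}
There is an absolute constant $v_0\ge64$ such that, if $v_0\le v\le\log H$ and $H^{1-4/v}\le w\le H$, then some integer $b$ satisfies
\[S(b;H,w)\ll HV_w\frac{\log v}{v\log_2v}.\]
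\end{lmm}
\begin{proof}
Let $u=4(\log v)/\log_2v$ and $y=H^{1/u}\le w$. For $u$ large and at most $4\log_2H$, the number of $y$-smooth integers up to $H$ is at most $Hu^{-u/2}$, by \cite[Corollary 1.3]{HT}. Here this is at most $H/v$. By Mertens' theorem, $O(H/v)$ integers up to $H$ have a prime factor exceeding $w$. Hence, if $b$ is divisible by every prime in $(y,w]$, only $O(H/v)$ values of $s$ survive these primes. Averaging over $b$ modulo $P_y$ multiplies the count by $V_y\ll uV_w$.
\end{proof}

The next proposition deals with the survivors, and is the main step of the paper.

\begin{prpstn}\label{prpstn:Main}
Let $r,H,T,Q$ be positive integers, with $r$ sufficiently large in terms of $\epsilon$, and suppose that
\[
x^\eta\le w\le x,\quad r\le\min(w^{1-\epsilon},x^{1/10}),\quad H\le x^2,\quad T\le X,\quad Q\mid P_w,\quad Q\le X^\epsilon.
\]
Let $b$ be an integer such that
\begin{equation}\label{eq:Hyp}
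S(n;H,w)\le\Bigl(\frac14-5\epsilon\Bigr)V_w\,x\log r\qquad\text{whenever }n\equiv b\pmod Q.
\end{equation}
Then, among the positive integers $n\le X$ with $n\equiv b\pmod Q$, the proportion for which each of the intervals
\begin{equation}\label{eq:Windows}
(n+tQH,\;n+tQH+H],\qquad t=0,1,\dots,T-1,
\end{equation}
contains a prime is $\ll r^{O(r)}/T+\exp(-x^{\eta/2})$.
\end{prpstn}

\begin{proof}[Proof of Theorem \ref{thrm:Main} from Proposition \ref{prpstn:Main}]
We may assume that $K$ is large, since otherwise the exceptional set may contain every prime. We begin by choosing parameters which satisfy \eqref{eq:Hyp}.

It is enough to prove \eqref{eq:Explicit} with $7\epsilon$ in place of $\epsilon$. For this we take
\[
H=\lfloor(\tfrac14-7\epsilon)x\log_2K\rfloor,\qquad r=\lfloor(\log K)^{1-2\epsilon}\rfloor,\qquad w=\max(x^\eta,\tfrac\epsilon2\log K).
\]
If $w=x^\eta$ we put $Q=1$. Provided $\eta$ is small in terms of $\epsilon$, \eqref{eq:FL} gives $S(n;H,w)\le(1+\epsilon)HV_w$ for all $n$. Otherwise we put $Q=P_w$, and by averaging we find $b$ with $S(b;H,w)\le HV_w$. Since $\log r\ge(1-3\epsilon)\log_2K$, we have \eqref{eq:Hyp} in both cases.

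For \eqref{eq:Main} we fix $\epsilon=1/100$. If $v\le v_0$, the claim follows from \eqref{eq:Explicit} applied to $\min(K,\lfloor\exp(x^{1/10})\rfloor)$. If $v>v_0$, then $\log K\ge x^{1/2}$, and we take
\[
H=\Bigl\lfloor cx(\log_2K)\frac{v\log_2v}{\log v}\Bigr\rfloor,\qquad r=\lfloor x^{1/10}\rfloor,\qquad w=\tfrac\epsilon2\log K,\qquad Q=P_w.
\]
We have $v\le\log x$ and $x\le H\le x(\log x)^2$, so
\[
\log\frac Hw\le3\log\frac{x\log x}{\log K}=\frac{3\log x}{v-16}\le\frac{4\log H}{v}.
\]
Lemma \ref{lmm:ER} now supplies $b$ with $S(b;H,w)\ll cV_wx\log x$. This gives \eqref{eq:Hyp} if $c$ is small enough.

All these choices satisfy the remaining hypotheses of the proposition, and also $Q\le K^\epsilon$, $H\le x\log K$ and $r\le(\log K)^{1-2\epsilon}$. Put $T=\lfloor K^{1/4}\rfloor$ and $U=\lfloor xK^{1/2}\rfloor$, so that $Q+TQH\le U$. Let $\mathcal E$ be the set of positive integers $m\le X$ such that $(m,m+U]$ does not contain $H$ consecutive composite numbers. Rounding each $m$ up to the next integer congruent to $b$ modulo $Q$, we deduce from Proposition \ref{prpstn:Main} that
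\begin{equation}\label{eq:Intervals}
\#\mathcal E\ll\delta X,\qquad\text{where }\delta=K^{-1/5}+\exp(-x^{\eta/2}).
\end{equation}

It remains to pass from intervals to primes. We discard the $O(U)$ primes in $(X-U,X]$. Suppose that $p_n\le X-U$ and that $d_{n+i}\le H$ for all $0\le i<K$. Then either $(p_n,p_n+2U]$ contains at least $K$ primes, or every integer of $[p_n,p_n+U]$ lies in $\mathcal E$.

The upper bound sieve gives $\#\{p\le X:p+h\text{ prime}\}\ll hX/(\varphi(h)x^2)$ uniformly for $h\ge1$. Hence there are $O(XU/x^2)$ pairs of primes with $p\le X$ and $p\le p'\le p+2U$. It follows that the first alternative holds for $O(XK^{-1/2}/x)$ primes $p_n$. By Cauchy's inequality, the number for which the second holds is at most
\[
\frac1U\sum_{m\in\mathcal E}\#\{p:m-U\le p\le m\}\ll\frac{(\#\mathcal E)^{1/2}}{U}\Bigl(\frac{XU^2}{x^2}\Bigr)^{1/2}\ll\delta^{1/2}\frac Xx.
\]
Since $\delta^{1/2}\ll\exp(-(\log K)^{\eta/3})$, the theorem follows.
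\end{proof}

\begin{proof}[Proof of Corollary \ref{crllry:Count}]
If $K$ is large and $K\le\pi(X)/4$, then the conclusion of Theorem \ref{thrm:Main} holds for at least $\pi(X)/2$ indices $n\le\pi(X)-K$. Each gap lies in at most $K$ blocks, so there are at least $\pi(X)/(2K)$ gaps of the stated size. For (1), take $K=\lfloor\frac12\exp(e^{(4+\epsilon)\lambda})\rfloor$ in \eqref{eq:Explicit}, with $\epsilon/100$ in place of $\epsilon$. For (2), take $K=\lfloor\exp(x/(\log x)^{C+1})\rfloor$ in \eqref{eq:Main}, so that $v\asymp_C(\log_2X)/\log_3X$.
\end{proof}

\section{The probabilistic method}
From now on we assume the hypotheses of Proposition \ref{prpstn:Main}. Put $z=\exp(x^{1/2})$ and $V=V_z\asymp x^{-1/2}$, and let $\xi$ be the indicator function of the integers coprime to $P_z$. Let $\mathcal P$ be the set of primes in $(z,X^{1/2}]$, and let $\mathcal D$ be the set of squarefree products of such primes. A \emph{divisor sum of length $\ell$} is a function
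\[
f(m)=\sum_{\substack{d\mid m\\ d\in\mathcal D,\ \log d\le\ell}}c_d.
\]
We write $\langle\,\cdot\,\rangle$ for the mean value of a periodic function, so that $\langle f\rangle=\sum_dc_d/d$.

We consider functions of an integer $n$ and of further integers $m_s$, indexed by $1\le s\le X^2$, and we average them in two ways.
\begin{itemize}
\item For $\E$ and $\Prob$, we choose $n$ uniformly from the positive integers $n\le X$ with $n\equiv b\pmod Q$, and we set $m_s=n+s$.
\item For $\E^*$, we choose $n$ uniformly modulo $P_z$ subject to $n\equiv b\pmod Q$, and we choose each $m_s$ uniformly modulo $\prod_{p\in\mathcal P}p$. All these choices are independent.
\end{itemize}
The first average is the one we need, and the second is easy to compute. They nearly agree on functions of low complexity. By a \emph{monomial} we mean a product
\begin{equation}\label{eq:Monomial}
\prod_{s\in A}\xi(n+s)f_s(m_s),\qquad\#A\le x^{1/9},
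\end{equation}
where the $f_s$ are divisor sums whose lengths total at most $(1-2\epsilon)x$ and whose coefficients satisfy $|c_{s,d}|\le x\cdot15^{\omega(d)}$. Here $\omega(d)$ is the number of prime factors of $d$.

\begin{lmm}\label{lmm:Transfer}
Let $\Phi$ be a linear combination of monomials, the absolute values of whose coefficients total at most $\exp(x^{1/5})$. Then $|\E\Phi-\E^*\Phi|\le\exp(-x^{1/4})$.
\end{lmm}
\begin{proof}
It suffices to treat a single monomial \eqref{eq:Monomial}, with an error $O(\exp(-x^{1/3}/2))$. Put $a=\#A$ and $\sigma=\E^*\prod_{s\in A}\xi(n+s)$. We expand the divisor sums, and consider a tuple $(d_s)_{s\in A}$ with least common multiple $D$. If the conditions $d_s\mid n+s$ are compatible, they confine $n$ to a single class modulo $QD\le X^{1-\epsilon}$.

We sieve this class by the primes up to $z$. The primes dividing $Q$ remove everything, in which case $\sigma=0$, or they remove nothing. Every other prime removes at most $a$ residue classes. We apply the Bonferroni inequalities, truncated after $h=\lceil x^{1/3}\rceil$ and after $h+1$ primes. The resulting main terms differ from $\sigma$ by at most $(a\log x)^{h+1}/(h+1)!\le e^{-h}$. They involve at most $(1+az)^{h+1}=X^{o(1)}$ residue classes, each counted with error $O(1)$. Hence
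\begin{equation}\label{eq:Bonferroni}
\E\prod_{s\in A}\xi(n+s)1_{d_s\mid n+s}=\frac{\sigma+O(e^{-h})}{D}.
\end{equation}

A prime of $\mathcal P$ can divide two members of a compatible tuple only if it divides the difference of two distinct elements of $A$. There are at most $x$ such primes, which we call exceptional. The sum of $D^{-1}\prod_s|c_{s,d_s}|$ over compatible tuples is at most $x^a\prod_{p\in\mathcal P}(1+\alpha_p)$, where $\alpha_p=16^a/p\le z^{-1/2}$ for exceptional $p$, and $\alpha_p=15a/p$ otherwise. This sum is therefore at most $x^{O(a)}$, and the tuples which are not pairwise coprime contribute at most $x^{O(a)}z^{-1/2}$ to it.

The average of the monomial under $\E^*$ is $\sigma\sum_{(d_s)}\prod_sc_{s,d_s}/d_s$. Here the tuples which are not pairwise coprime contribute at most $x^{O(a)}\sum_{p>z}p^{-2}$ in absolute value. Every pairwise coprime tuple is compatible and has $D=\prod_sd_s$. So \eqref{eq:Bonferroni} shows that the two averages differ by $\ll x^{O(a)}(e^{-h}+z^{-1/2})$, which is acceptable.
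\end{proof}

We also need to know that $k(n)=S(n;H,z)$ is rarely large. Put
\[
k_0=\Bigl(\frac14-4\epsilon\Bigr)Vx\log r,\qquad I=\lfloor\min(w^{1-\epsilon/2},x^{1/9})\rfloor.
\]
Our hypotheses give
\begin{equation}\label{eq:Sizes}
r\log x=o(I),\qquad I\ge x^{2\eta/3},\qquad I=o(w),\qquad I=o(k_0).
\end{equation}

\begin{lmm}\label{lmm:Rough}
For $0\le i\le I$ we have $\E^*\binom{k(n)}{i}\le((1-3\epsilon)k_0)^i/i!$. For $0\le t<T$ we have $\Prob(k(n+tQH)>k_0)\ll e^{-\epsilon I}$.
\end{lmm}
\begin{proof}
Fix $n$ modulo $P_w$. By \eqref{eq:Hyp}, at most $(1-4\epsilon)k_0V_w/V$ values of $s\le H$ survive the primes up to $w$. Take any $i$ of these values, and suppose that they occupy $\nu_p$ classes modulo $p$. Each of their non-zero differences has at most $2/\eta$ prime factors exceeding $w$, so $\sum_{p>w}(i-\nu_p)\ll i^2$. The probability that all $i$ values survive the primes in $(w,z]$ is therefore
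\[
\prod_{w<p\le z}\Bigl(1-\frac{\nu_p}p\Bigr)\le\prod_{w<p\le z}\Bigl(1-\frac1p\Bigr)^{\nu_p}\le\Bigl(\frac{V}{V_w}e^{O(i/w)}\Bigr)^i.
\]
Since $I=o(w)$, this proves the first claim.

The function $\binom{k(n+tQH)}{I}$ is a sum of $\binom HI\le\exp(x^{1/5})$ monomials, and its average under $\E^*$ does not depend on $t$. By Lemma \ref{lmm:Transfer}, its average under $\E$ is at most $2((1-3\epsilon)k_0)^I/I!$. When $k(n+tQH)>k_0$, the function is at least $((1-\epsilon)k_0)^I/I!$. Markov's inequality gives the second claim.
\end{proof}

\section{Sieve minorants}\label{sec:Idea}
We seek a function $M$ which is non-positive whenever $(n,n+H]$ contains a prime, but which has positive mean and a small second moment. Under $\E^*$, translates of $M$ to disjoint intervals are independent once $n$ is given. Their average over the $T$ intervals \eqref{eq:Windows} should then be positive for almost all $n$. Using the variance of a sieve minorant in this way goes back to Friedlander's work on almost primes in short intervals; see \cite{Matomaki} and the references there. This section is motivation only.

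We will construct divisor sums $g_\ell$ of length $\ell$ which equal $1$ at large primes, have mean zero, and have mean square $\asymp1/(V\ell)$. The product of $1-g_\ell(n+s)$ over the $k$ values of $s$ with $\xi(n+s)=1$ vanishes if any $n+s$ is prime. In mean square, a typical term in its expansion has about $k/(V\ell)$ factors, and hence total length about $k/V$. If we replace $g_\ell$ by the average of $J$ orthogonal functions of this kind, the total length falls to about $k/(JV)$. So the expansion can be truncated at a length comparable with $x$, provided that $k$ is a small multiple of $JVx$. This saving from many scales is the idea of \cite{OAIlong}, and the truncation is like that in the Maynard--Tao sieve \cite{MaynardSmall}.

In \cite{OAIlong}, the integer $n$ is first fixed modulo all primes up to a multiple of $\log X$, and almost all available scales are used. Each of these steps concentrates the weight on a very thin set. We instead attach the factor $\xi(n+s)$ to each $g_\ell(n+s)$, so that the weight itself imposes no congruence on $n$. We also keep only lengths $\ell\gg x/r$, which leaves $J\asymp\log r$ scales. The truncated product then has degree at most $r$, and the second moment of $M$ is bounded in terms of $r$ alone.

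\section{Setup}
For $p\in\mathcal P$ and $d\in\mathcal D$ we put
\[
\psi_p(m)=\frac{1-p1_{p\mid m}}{p-1},\qquad\psi_d=\prod_{p\mid d}\psi_p.
\]
The functions $\psi_d$ are orthogonal, with $\langle\psi_d^2\rangle=1/\varphi(d)$. Fix a smooth function $\theta:\mathbb R\to[0,1]$, supported in $(e^{-\epsilon},1)$, with $\int\theta\ge(1-\epsilon)\epsilon$. For $x^{2/3}\le\ell\le\epsilon x$ we define
\[
g_\ell=\frac1{B_\ell}\sum_{d\in\mathcal D}\theta\Bigl(\frac{\log d}\ell\Bigr)\psi_d,\qquad B_\ell=\sum_{d\in\mathcal D}\frac1{\varphi(d)}\theta\Bigl(\frac{\log d}\ell\Bigr).
\]
Then $g_\ell(m)=1$ for every prime $m>X^{1/2}$. Also $\langle g_\ell\rangle=0$, and $\langle g_\ell g_{\ell'}\rangle=0$ when $\ell'\ge e^\epsilon\ell$. We choose
\[
\tau=\Bigl(\frac14-2\epsilon\Bigr)x,\qquad J=\Bigl\lfloor\frac{(1-\epsilon)\log r}\epsilon\Bigr\rfloor,\qquad\ell_0=0,\qquad\ell_j=\frac{\tau e^{\epsilon j}}r\quad(1\le j\le J).
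\]
Since $r$ is large and at most $x^{1/10}$, we have
\begin{equation}\label{eq:Scales}
x^{2/3}\le\ell_1\le\ell_J\le xr^{-\epsilon}\le\epsilon x/2,\qquad\epsilon J\ge(1-2\epsilon)\log r.
\end{equation}

For $\bj=(j_1,\dots,j_H)\in\{0,\dots,J\}^H$, let $|\bj|=\sum_s\ell_{j_s}$ and
\[
\Pi_\bj=\prod_{s:\,j_s\ne0}\Bigl(-\frac1J\,\xi(n+s)\,g_{\ell_{j_s}}(m_s)\Bigr).
\]
If $|\bj|\le\tau$, this product has at most $r$ factors. The function
\[
\kappa(u)=1_{u\le\tau}-\frac1J\sum_{j=1}^J1_{u+\ell_j\le\tau}
\]
takes values in $[0,1]$, and vanishes unless $\tau-\ell_J<u\le\tau$. We define
\begin{equation}\label{eq:M}
\begin{gathered}
F=\sum_{|\bj|\le\tau}\Pi_\bj,\qquad F_s=\sum_{\bj:\,j_s=0}\kappa(|\bj|)\Pi_\bj,\\
M=F^2-\sum_{s=1}^H\xi(n+s)\,g_{\epsilon x}(m_s)^2F_s^2.
\end{gathered}
\end{equation}
Suppose that $m_s=n+s$ is a prime greater than $X^{1/2}$, for some $s\le H$. Summing first over $j_s$ shows that $F=F_s$, so the $s$-th term of the sum in $M$ equals $F^2$. The other terms of that sum are non-negative. Therefore
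\begin{equation}\label{eq:Minorant}
M\le0\quad\text{if $m_s=n+s$ is a prime greater than $X^{1/2}$ for some $s\le H$.}
\end{equation}
Finally, we write $\overline M(n)=\E^*(M\mid n)$.

\section{Sieve estimates}
We begin with the functions $g_\ell$, and then estimate the first two moments of $M$.

\begin{lmm}\label{lmm:g}
Let $x^{2/3}\le\ell\le\epsilon x$. Then $g_\ell$ is a divisor sum of length $\ell$ with coefficients $O(1)$, and
\[
\langle g_\ell^2\rangle\le\frac1{(1-2\epsilon)\epsilon V\ell},\qquad\langle|g_\ell|^\nu\rangle\ll\frac1{V\ell}\quad(\nu=1,2,3,4).
\]
\end{lmm}
\begin{proof}
By \eqref{eq:FL}, the upper bound preceding it, and partial summation,
\begin{equation}\label{eq:RoughSum}
\sum_{d\in\mathcal D,\ \log d\le u}\frac1{\varphi(d)}=(1+o(1))Vu\qquad(x^{3/5}\le u\le x/2).
\end{equation}
Here we used that $d/\varphi(d)=1+O(x/z)$, and that integers which are not squarefree contribute $O(x/z)$ to the sum of $\xi(d)/d$. A further partial summation gives $B_\ell=(1+o(1))V\ell\int\theta\ge(1-2\epsilon)\epsilon V\ell$. Since $\theta^2\le\theta$, orthogonality gives $\langle g_\ell^2\rangle\le1/B_\ell$.

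We have $\psi_d(m)=\varphi(d)^{-1}\sum_{q\mid(d,m)}\mu(q)q$. So the coefficient of $1_{q\mid m}$ in $g_\ell(m)$ vanishes if $\log q>\ell$. Otherwise, by \eqref{eq:RoughSum}, it is $\ll qV\ell/(\varphi(q)B_\ell)\ll1$.

For the remaining moments we use Fourier inversion, as in \cite{MaynardLarge,Polymath}. Write $\theta(u)=\int_{\mathbb R}\hat\theta(y)e^{iuy}\,dy$, with $\hat\theta$ rapidly decreasing. Then
\begin{equation}\label{eq:Fourier}
B_\ell g_\ell=\int_{\mathbb R}\hat\theta(y)\prod_{z<p\le e^\ell}(1+p^{iy/\ell}\psi_p)\,dy.
\end{equation}
The function $\psi_p$ equals $-1$ on one residue class and $1/(p-1)$ on the others. Hence
\[
\langle|1+p^{iy/\ell}\psi_p|^\nu\rangle\le\Bigl(\frac p{p-1}\Bigr)^{\nu-1}+\frac8p\min\Bigl(2,\frac{|y|\log p}\ell\Bigr).
\]
Splitting at $\log p=\ell/(2+|y|)$ and using Mertens' estimates, we find that
\[
\sum_{p\le e^\ell}\frac1p\min\Bigl(2,\frac{|y|\log p}\ell\Bigr)\le2\log(2+|y|)+O(1).
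\]
The $\nu$-th absolute moment of the product in \eqref{eq:Fourier} is therefore $\ll(V\ell)^{\nu-1}(2+|y|)^{16}$. Minkowski's inequality gives $B_\ell^\nu\langle|g_\ell|^\nu\rangle\ll(V\ell)^{\nu-1}$, as required.
\end{proof}

\begin{lmm}\label{lmm:Mean}
If $k(n)\le k_0$, then $\overline M(n)\ge1/2$.
\end{lmm}
\begin{proof}
Write $k=k(n)$. Put $a_0=1$ and $a_j=\langle g_{\ell_j}^2\rangle/J^2$ for $1\le j\le J$, and let $a=\sum_{j=0}^Ja_j\ge1$. The product $\Pi_\bj$ vanishes unless $\bj$ is supported on the $k$ values of $s$ with $\xi(n+s)=1$. Given $n$, the remaining $\Pi_\bj$ are orthogonal, with mean square $\prod_sa_{j_s}$.

Let $Z_i$ be a sum of $i$ independent random variables, each equal to $\ell_j$ with probability $a_j/a$ for $0\le j\le J$. Let $\rho$ be the probability that $Z_k>\tau-\ell_J$. For $k\ge1$, the probability that $Z_{k-1}>\tau-\ell_J$ is at most $\rho$. Recalling the support of $\kappa$, we obtain
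\[
\E^*(F^2\mid n)\ge a^k(1-\rho),\qquad\xi(n+s)\,\E^*(F_s^2\mid n)\le a^k\rho.
\]
Since $F_s$ does not involve $m_s$, it follows that
\begin{equation}\label{eq:MeanBound}
\overline M(n)\ge a^k\bigl(1-\rho-k\langle g_{\epsilon x}^2\rangle\rho\bigr).
\end{equation}

By Lemma \ref{lmm:g} and \eqref{eq:Scales}, the mean of $Z_k$ is at most
\[
k_0\sum_{j=1}^Ja_j\ell_j\le\frac{k_0}{(1-2\epsilon)\epsilon JV}\le\frac{(1/4-4\epsilon)x}{(1-2\epsilon)^2}\le\tau-\epsilon x.
\]
Its variance is at most $\ell_J$ times its mean, and so is at most $x^2r^{-\epsilon}$. As $\ell_J\le\epsilon x/2$, Chebyshev's inequality gives $\rho\le4\epsilon^{-2}r^{-\epsilon}$. Lemma \ref{lmm:g} also gives $k\langle g_{\epsilon x}^2\rangle\le\epsilon^{-2}\log r$. For large $r$, the result now follows from \eqref{eq:MeanBound}.
\end{proof}

\begin{lmm}\label{lmm:Second}
We have $\E^*M^2\le r^{O(r)}$.
\end{lmm}
\begin{proof}
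Put
\[
\gamma_s=\xi(n+s)\Bigl(|g_{\epsilon x}(m_s)|+\frac1J\sum_{j=1}^J|g_{\ell_j}(m_s)|\Bigr),\qquad W=\sum_{\substack{A\subseteq\{1,\dots,H\}\\ \#A\le r+1}}\ \prod_{s\in A}\gamma_s.
\]
Then $|F|\le W$ and $\sum_s\gamma_s|F_s|\le(r+1)W$, so $|M|\le(r+1)^2W^2$.

By Lemma \ref{lmm:g}, there is a number $\beta\ll r/(Vx)$ such that $\E^*(\gamma_s^\nu\mid n)\le\beta\xi(n+s)$ for $\nu=1,2,3,4$. We expand $W^4$ and group the quadruples of sets by their union. A set of size $i$ is the union of at most $15^i$ quadruples. Since $4r+4\le I$, independence and Lemma \ref{lmm:Rough} give
\[
\E^*W^4\le\sum_{i\le4r+4}(15\beta)^i\,\E^*\binom{k(n)}i\le\exp(15\beta k_0).
\]
As $\beta k_0\ll r\log r$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Main}]
Put $\Gamma=(H+1)^{2r+1}$. By \eqref{eq:M}, the function $M$ is a linear combination of products of the form \eqref{eq:Monomial}, with coefficients of total absolute value at most $\Gamma$. In each of these products we have $\#A\le2r+1$, every $f_s$ is a product of at most two functions $g_\ell$, and the lengths total at most $2\tau+2\epsilon x=(1/2-2\epsilon)x$.

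We obtain $\overline M$ by replacing each $f_s$ with $\langle f_s\rangle$, and $|\langle f_s\rangle|\le1$ by Lemma \ref{lmm:g}. In particular $|\overline M|\le\Gamma$, so Lemma \ref{lmm:Mean} gives
\begin{equation}\label{eq:Lower}
\overline M(n)\ge\tfrac12-2\Gamma1_{k(n)>k_0}.
\end{equation}

Let $M_t$ be the result of replacing $n$ by $n+tQH$ and $m_s$ by $m_{s+tQH}$ in $M$, and put $\Delta_t=M_t-\overline M(n+tQH)$. Different values of $t$ involve disjoint sets of the variables $m_s$. Hence
\[
\E^*\Delta_t\Delta_{t'}=0\quad(t\ne t'),\qquad\E^*\Delta_t^2\le\E^*M^2.
\]
A product of at most four functions $g_\ell$ is a divisor sum with coefficients $O(15^{\omega(d)})$. So each $\Delta_t\Delta_{t'}$ is a linear combination of monomials, with $\#A\le4r+2$ and total length at most $(1-4\epsilon)x$. Its coefficients have total absolute value at most $4\Gamma^2\le\exp(x^{1/5})$. Lemmas \ref{lmm:Transfer} and \ref{lmm:Second} therefore give
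\begin{equation}\label{eq:Variance}
\E\Bigl(\frac1T\sum_{0\le t<T}\Delta_t\Bigr)^2\le\frac{r^{O(r)}}T+\exp(-x^{1/4}).
\end{equation}

The integers $n\le X^{1/2}$ form a negligible proportion of those under consideration. Suppose that $n>X^{1/2}$ and that each interval \eqref{eq:Windows} contains a prime. Then $M_t\le0$ for every $t$, by \eqref{eq:Minorant}. In view of \eqref{eq:Lower}, at least one of the inequalities
\[
\frac1T\sum_{0\le t<T}\Delta_t\le-\frac14,\qquad\frac{2\Gamma}T\sum_{0\le t<T}1_{k(n+tQH)>k_0}\ge\frac14
\]
must hold. By \eqref{eq:Variance}, the first has probability $\ll r^{O(r)}/T+\exp(-x^{1/4})$. By Lemma \ref{lmm:Rough} and Markov's inequality, the second has probability $\ll\Gamma e^{-\epsilon I}$, which is $\ll\exp(-x^{\eta/2})$ by \eqref{eq:Sizes}. This proves Proposition \ref{prpstn:Main}, and with it Theorem \ref{thrm:Main}.
\end{proof}

\end{document}
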